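# Maximal invariant tori and almost periodicity of typical small solutions of NLS without external parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider nonlinear Schrödinger equations on the circle with an analytic nonlinearity, a nonzero cubic term and no potential. We prove that most small linear tori persist, for every prescribed amplitude profile that decays at least like $e^{-C\log^2|j|}$ with $C$ large. For regular profiles, such as $e^{-\sqrt{|j|}}$, the tori satisfy Bourgain's two-sided bound on every Fourier mode, and small Gaussian initial data lie on them with probability close to one.

## 1. Introduction

We study
$$\mathrm i\partial_tu+\partial_x^2u=f(|u|^2)u,\qquad x\in\mathbb T=\mathbb R/2\pi\mathbb Z,\tag{1}$$
where $f$ is real analytic near $0$, $f(0)=0$ and $f'(0)\ne0$. We identify $u=\sum u_je^{\mathrm ijx}$ with its Fourier coefficients. The linear equation preserves each torus $T_\xi=\{u:|u_j|^2=\xi_j\text{ for all }j\}$.

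### Previous results

Kuksin and Pöschel [KP] proved that most small finite-dimensional tori persist.

When a random convolution potential is added to the equation, much more is known. For the quintic equation, Bourgain [B05] constructed *maximal* tori, on which $\frac12\sqrt{\xi_j}\le|u_j|\le2\sqrt{\xi_j}$ for all $j$, with $\xi_j\asymp e^{-c\sqrt{|j|}}$. See also [BMP]. Cong [C] reached the decay $e^{-c\log^\theta|j|}$ with $\theta>2$. Biasco, Corsi, Gentile and Procesi [BCGP] showed that most small Gevrey data give almost periodic solutions.

For (1) itself, the best results are the following.

* Bernier, Grébert and Robert [BGR] constructed non-resonant infinite-dimensional tori accumulating on the Kuksin–Pöschel tori. They need $f$ entire with a growth condition and a sparse set of excited modes. They do not control the decay of the amplitudes.
* Bernier and Procesi [BP] allowed analytic $f$ and any set of modes, and obtained Lagrangian tori. Their amplitudes decay superexponentially, at a rate imposed by the construction, and one rational relation between the frequencies is not excluded.

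Bernier and Procesi note that their tori are not maximal and that maximal tori are known only with random potentials. They also describe the preservation of the actions of typical small solutions of (1) for all times as fully open. It is known for long finite times [B00, BFG]. Existence of small full-dimensional tori for a parameterless NLS is also stated in the preprint [TL]. Sparse tori for other parameterless equations are constructed in [WY, H].

### New results

Put $\langle j\rangle=1+|j|$ and $\varpi_j=\langle j\rangle^pe^{\mathfrak a|j|}$, with $p\ge1$ and $\mathfrak a\ge0$. Solutions are mild solutions in the Banach algebra $\ell^1_\varpi\subset H^p$ with norm $\|u\|_\varpi=\sum\varpi_j|u_j|$.

Let $(X_j)_{j\in\mathbb Z}$ be i.i.d. nonnegative random variables with finite mean and with a density of bounded variation on $\mathbb R$. Put $\kappa=1/200$. The absolute constant $L$ is fixed in Section 2.

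**Theorem 1 (prescribed amplitudes).** There is $\varepsilon_0>0$, depending only on $f$, $\varpi$ and the law of $X_0$, with the following property. Let $0<\varepsilon<\varepsilon_0$, let
$$0\le a_j\le\varpi_j^{-10}e^{-L\log^2\langle j\rangle},\tag{2}$$
and put $\xi_j=\varepsilon^2a_j^2X_j$. With probability at least $1-\varepsilon^\kappa$ there are a continuous injection $\Phi:T_\xi\to\ell^1_\varpi$ and $\omega\in\mathbb R^{\mathbb Z}$ such that:

1. $t\mapsto\Phi\big((e^{-\mathrm i\omega_jt}z_j)_j\big)$ solves (1) for every $z\in T_\xi$;
2. $\|\Phi(z)-z\|_\varpi\le\varepsilon^{1+\kappa}$, and $\big|\omega_j-j^2-f'(0)(2\sum_i\xi_i-\xi_j)\big|\le\varepsilon^{2+\kappa}$ for all $j$;
3. the frequencies $\omega_j$ with $a_j\ne0$ are rationally independent.

If $a$ has infinite support, these solutions are almost periodic and not quasi-periodic (see the appendix of [BGR]). The accumulation statement of [BGR] also follows, with all modes excited.

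**Corollary.** Let all $a_j$ be positive and let $S\subset\mathbb Z$ be finite. With probability at least $1-2\varepsilon^\kappa$, the finite-dimensional torus with profile $a\mathbf 1_S$ is a Hausdorff limit of non-resonant invariant tori with all $\xi_j>0$.

Call $a_j=e^{-w(|j|)}$ a *regular profile* if $w\ge0$ is nondecreasing, is $C^1$ for large $t$, and
$$\liminf_{t\to\infty}\frac{w(t)}{\log^2t}>L,\qquad 1\le tw'(t)\le\tfrac12w(t)\quad\text{for large }t.$$
Examples are $w=ct^\theta$ with $0<\theta\le\frac12$, and $w=c\log^\theta(1+t)$ with $\theta>2$, or with $\theta=2$ and $c>L$. In the next two theorems $a$ is regular, $\mathfrak a=0$, $p\geq 1$ is arbitrary, and $\varepsilon$ is small in terms of $f,w,p$.

**Theorem 2 (maximal tori).** Let $X_0$ be uniform on $[1,2]$ or standard exponential. With probability at least $1-\varepsilon^\kappa$, the conclusions of Theorem 1 hold and
$$\big||u_j|-\sqrt{\xi_j}\big|\le\varepsilon^\kappa\sqrt{\xi_j}\qquad\text{for all }u\in\Phi(T_\xi),\ j\in\mathbb Z.$$

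**Theorem 3 (typical solutions).** Let $g_j$ be independent standard complex Gaussians. With probability at least $1-\varepsilon^\kappa$, the initial datum
$$u(0)=\varepsilon\sum_ja_jg_je^{\mathrm ijx}$$
lies on one of the tori of Theorem 2. The solution of (1) is then global, almost periodic and not quasi-periodic, and
$$\sup_{t\in\mathbb R}\ \sup_{j\in\mathbb Z}\ \Big|\frac{|u_j(t)|}{|u_j(0)|}-1\Big|\le\varepsilon^\kappa .$$

Theorems 2 and 3 answer the two questions above for regular profiles. We do not treat polynomial decay, linear stability, or the tangent cones studied in [BP].

### Method

At each step the actions are localized to an accuracy $s$, and the nonlinear part of the Hamiltonian is kept of size about $s^2$. The radius allowed to a mode shrinks like $s^{1/2}$ while the mode is very high, and then like $s^{1/3}$, until it *freezes* somewhat above the true amplitude.

A monomial with four very high factors, or six unfrozen ones, shrinks like $s^2$ by itself and need not be removed. A nontrivial resonance of the frequencies $j^2$ needs six factors. So every resonant term that must be removed contains a frozen mode. The action of that mode is much larger than $s$, and it modulates the small divisor.

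The proof is self-contained but uses ideas from earlier work:

* the twist coming from the cubic term [KP];
* expansions in recentred actions [B05];
* growing sets of modes [FSW, P02], and slowly converging iterations [P11];
* dispersive smoothing to control the amplitude–frequency map [BGR], with a separate treatment of the non-decaying terms [BGR, BP].

## 2. Scales and cells

Let $\mathsf F'=f$ and $\mathsf F(0)=0$. Put $\beta=\sqrt\varepsilon$, $u(t)=\beta z(\beta^2t)$ and $I_j=|z_j|^2$. With $V_G=-\mathrm i\partial_{\bar z}G$, equation (1) becomes $\dot z=V_{H_0}(z)$, where
$$H_0=\beta^{-2}\sum_jj^2I_j+R_0,\qquad R_0=\beta^{-4}\int_{\mathbb T}\mathsf F(\beta^2|z|^2)\,\frac{dx}{2\pi}.$$
The Poisson bracket is $\{F,G\}=\mathrm i\sum_j(\partial_{\bar z_j}F\,\partial_{z_j}G-\partial_{z_j}F\,\partial_{\bar z_j}G)$. From now on $\alpha_j=\beta a_j$ and $\xi_j=\alpha_j^2X_j$.

Fix a large integer $N$, put $L=2000N$, and define
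$$s_0=\beta,\qquad s_{n+1}=s_n^{1+1/N},\qquad J_n=s_n^{-1/(6N)},\qquad\Lambda_n=\log J_n .$$
When the level $n$ is fixed we omit it. Thus $s_{n+1}=J^{-6}s$.

**Convention.** We write $x\preceq y$ if $x\le J^Cy$ with $C$ absolute, in particular independent of $N$. Finitely many such exponents occur. We choose $N$ so large that $J^C\le s^{-1/2000}$ for all of them. We then take $\beta$ so small that $J_0^{1/N}$ exceeds every constant that occurs, and $\sum_{l\ge n}s_l^\theta\le2s_n^\theta$ for each exponent $\theta>0$ used below.

A mode $j$ is *low* at level $n$ if $\langle j\rangle\le J$, and *high* otherwise. It is *new* if it is high at level $n$ and low at level $n+1$. Put
$$\lambda_{n,j}=\Lambda_n^{-1}+2\log\langle j\rangle\,\mathbf 1_{\Lambda_n\le j^2},\qquad b_{n,j}=\alpha_j^{4/5}\exp\sum_{l\ge n}\lambda_{l,j}.$$
At most $4N\log\langle j\rangle$ levels satisfy $\Lambda_l\le j^2$. Hence $\sum_l\lambda_{l,j}\le1+8N\log^2\langle j\rangle$, and (2) gives
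$$\alpha_j^{4/5}\le b_{n,j}\le\alpha_j^{0.79}\langle j\rangle^{-N-4},\qquad\sum_{j\text{ high}}\alpha_j^{0.79}\le s^{10}.\tag{3}$$

The radii of level $n$, for low modes, low actions and high modes respectively, are
$$\rho_{n,j}=\max\big(b_{n,j},\,s_n^{1/3}\langle j\rangle^{-N-4}\big),\qquad\sigma_n=s_nJ_n^{-9},\qquad r_n=s_n^{1/2}J_n^{-1}.$$
We also use the smaller radii
$$\rho'_j=\rho_{n+1,j},\qquad\sigma'=J^{-6}\sigma,\qquad r'=J^{-3}r,$$
still with the level-$n$ splitting into low and high modes.

A low mode is *frozen* if $b_{n+1,j}>s_{n+1}^{1/3}\langle j\rangle^{-N-4}$. By (3),
$$j\text{ frozen}\ \Longrightarrow\ \beta^2\ge\alpha_j^2\ge s^{0.85}.\tag{4}$$
In particular no mode is frozen at level $0$.

Put $\mu_j=e^{-\lambda_{n,j}}$ for frozen modes and $\mu_j=J^{-2}$ for the other low modes. Then
$$\rho_j'\le\mu_j\rho_j,\qquad\mu_j\le e^{-1/\Lambda},\qquad\mu_j\le\langle j\rangle^{-2}\ \text{ if }j^2\ge\Lambda.\tag{5}$$

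Call $\xi$ *admissible* if $\varpi_j\sqrt{\xi_j}\le\frac12\alpha_j^{4/5}$ for all $j$. Since $\varpi_j\le\alpha_j^{-1/10}$, Markov's inequality shows that admissibility fails with probability $O(\beta^{1/5})$.

Let $h_n$ be the largest power of $2$ not exceeding $s_n^{1.01}$, and put $c_n(\xi)_j=h_n\lfloor\xi_j/h_n\rfloor$. A *cell* of level $n$ is a set $\{\xi:c_n(\xi)=c\}$ that contains an admissible point. Cells are nested, there are finitely many at each level, and $c_0=0$. By (3), both $c_n$ and $c_{n+1}$ vanish on the high modes of level $n$.

We have $\rho_j\ge s^{1/2}J^{-4}$ and $\rho'_j\ge s^{1/2}J^{-6}$. So both triples of radii satisfy
$$c_j+\sigma\le\rho_j^2,\qquad2\sigma\le r^2.\tag{6}$$
Also $\sigma_{n+1}=J^{-9/N}\sigma'$, $r_{n+1}=J^{-1/N}r'$, $r'=J^{-3N-4}$, and $\sum_{j\text{ new}}\rho_{n+1,j}\le5J^{-3N-5}$. Hence
$$\sigma_{n+1}+2h_n\le\sigma',\qquad r_{n+1}+2\sum_{j\text{ new}}\rho_{n+1,j}\le r'.\tag{7}$$

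## 3. Norms

Fix a cell of level $n$ with corner $c$, and put $y_j=I_j-c_j$ for low $j$. For a finitely supported integer vector $k$, write $z^k=\prod_jz_j^{k_j^+}\bar z_j^{k_j^-}$. The products $\mathfrak m=z^ky^m$, with $k,m$ supported on low modes, form a basis of the polynomials in the low variables.

We consider series $F=\sum_{\mathfrak m,q}\mathfrak m\,P_{\mathfrak m,q}$, where $P_{\mathfrak m,q}$ is homogeneous of degree $q$ in the high variables $z_j,\bar z_j$. Write such a polynomial $P$ as a sum over ordered $q$-tuples of variables with symmetric coefficients, and let $|P|$ be the supremum of their moduli. Define
$$\|F\|=\sum_{\mathfrak m=z^ky^m}\ \sum_{q\ge0}\Big(\prod_j\rho_j^{|k_j|}\Big)\sigma^{|m|_1}\,r^q\,|P_{\mathfrak m,q}|.$$
The norm $\|F\|'$ is defined with the primed radii. Deleting monomials does not increase these norms.

A monomial is a *low part* $\mathfrak m$ times a product of high variables. Its *degree* is its number of factors $z_j,\bar z_j,y_j$. Its *character* $k$ is the vector of exponents of the $z_j$ minus those of the $\bar z_j$, over all modes.

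A *Hamiltonian* is a series all of whose characters satisfy $\sum k_j=\sum jk_j=0$ (conservation of mass and momentum). Its part of character $0$ is denoted $F^{\rm int}$.

**Lemma 1.** For either triple of radii, $\|FG\|\le\|F\|\|G\|$. If $F,G$ are Hamiltonians of degrees at most $d,d'$, then
$$\|\{F,G\}\|\le dd'\sigma^{-1}\|F\|\|G\|.\tag{8}$$
After re-expansion in any subcell of level $n+1$, we have $\|F\|_{n+1}\le\|F\|'$.

*Proof.* Symmetrization gives $|PP'|\le|P||P'|$. Replacing $z_j\bar z_j$ by $c_j+y_j$ does not increase the weight, by (6). This proves the product bound.

The bracket of two low generators $x,x'\in\{z_j,\bar z_j,y_j\}$ has norm at most $\sigma^{-1}\|x\|\|x'\|$. In a contraction of high variables, momentum conservation determines the contracted mode, for each of the two signs. Hence $|\{P,P'\}|\le2qq'|P||P'|$. Leibniz's rule and (6) give (8).

At level $n+1$, the old variable $y_j$ has norm at most $\sigma_{n+1}+h_n$. Split the variables of $P$ into new ones and those that remain high. This gives
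$$\|P\|_{n+1}\le|P|\Big(r_{n+1}+2\sum_{j\text{ new}}\rho_{n+1,j}\Big)^q.\tag{9}$$
The last claim follows from (7). ∎

The next norm records that the coefficient of a high action $I_i$ is almost independent of $i$. Let $A=(i,i')$ be a pair of distinct high modes. Expand $F$ in powers of $z_i,\bar z_i,z_{i'},\bar z_{i'}$, and let $F^i,F^{i'}$ be the coefficients of the monomials $I_i,I_{i'}$. Put
$$E_AF=I_i\,(F^i-F^{i'}).$$
Then $\|E_AF\|\le2\|F\|$, and $E_AE_B=E_BE_A$ for disjoint pairs. Define
$$\Gamma_{ij}=\frac1{\max(\langle i\rangle,\langle j\rangle)\,\min(\langle i\rangle,\langle j\rangle,\langle|i|-|j|\rangle)},\qquad\theta_A=\max_{i\in A}\frac1{\langle i\rangle},\qquad\theta_{AB}=\max_{i\in A,\,j\in B}\Gamma_{ij}.$$
Note that $\sum_{i,j}\Gamma_{ij}^2<\infty$ and $\theta_A\theta_B\le\theta_{AB}$. Set
$$\mathcal N(F)=\|F\|+\sup_A\frac{\|E_AF\|}{\theta_A}+\sup_{A\cap B=\emptyset}\frac{\|E_AE_BF\|}{\theta_{AB}},$$
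and define $\mathcal N'$ likewise.

The operator $E_A$ preserves the low part, the number of high factors and the character of each monomial. So selecting monomials according to these data does not increase $\mathcal N$. Lemma 1 gives $\mathcal N_{n+1}\le\mathcal N'$.

For finitely supported $v$, put $|v|_*=|v|_2+|\sum_jv_j|$. For a matrix $\mathsf G$, let $[\mathsf G]$ be the best constant in $|v\cdot\mathsf Gk|\le[\mathsf G]\,|v|_*|k|_*$.

**Lemma 2.** Let $G=G^{\rm int}$, viewed as a series in the actions, and suppose $\mathcal N'(G)\le g$. Let $I=c+y$ have no high components, with $|y|_\infty\le h_n$. Then
$$|\nabla G(I)|_\infty\preceq g/s,\qquad[D^2G(I)]\preceq g/s^2,\qquad[D^2G(I)-D^2G(c)]\preceq gh_n/s^3.$$

*Proof.* Let $y$ be complex with $|y|_\infty\le\sigma'/2$. Put $\mathsf G=D^2G(c+y)$ and $\bar g=g/s^2$. The definition of the norm and Cauchy's inequality give the gradient bound and $|\mathsf G_{ij}|\preceq\bar g$. Applied to $E_AG$ and $E_AE_BG$, with $A=(i,i')$ and $B=(j,j')$, they give
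$$|\mathsf G_{ij}-\mathsf G_{i'j}|\preceq\bar g\,\theta_A\quad(\text{any }j\notin A),\qquad|\mathsf G_{ij}-\mathsf G_{i'j}-\mathsf G_{ij'}+\mathsf G_{i'j'}|\preceq\bar g\,\theta_{AB}.$$
By the first inequality and symmetry, the limits $\tau_j=\lim_{|i|\to\infty}\mathsf G_{ij}$ and $\tau=\lim_{|j|\to\infty}\tau_j$ exist. Moreover $|\tau|\preceq\bar g$ and $|\tau_j-\tau|\preceq\bar g/\langle j\rangle$. Write
$$\mathsf G_{ij}=\tau+(\tau_i-\tau)+(\tau_j-\tau)+\tilde{\mathsf G}_{ij}.$$

We claim that $|\tilde{\mathsf G}_{ij}|\preceq\bar g\,\Gamma_{ij}$ for $i\ne j$. If both modes are high, let $i'$ and then $j'$ tend to infinity in the second inequality. If only $i$ is high, use the first inequality and $\langle j\rangle\le J$. If both are low, the claim is trivial.

So $\tilde{\mathsf G}$ is a bounded diagonal matrix plus a Hilbert–Schmidt matrix, and $(\tau_j-\tau)_j\in\ell^2$, all with norms $\preceq\bar g$. Hence $[\mathsf G]\preceq\bar g$. Cauchy's inequality in $y$ gives the last estimate. ∎

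## 4. The iteration

### Relevant monomials

The *contraction factor* of a monomial with low part $z^ky^m$ and $q$ high factors is
$$J^{-6|m|_1-3q}\prod_{j\text{ low}}\mu_j^{|k_j|}.$$
By (5), it bounds the ratio of the primed to the unprimed weight. The monomial is *relevant* if this factor exceeds $J^{-12}$. Split each Hamiltonian as
$$R=R^{\rm lin}+R^{\rm rel}+R^{\rm irr}.$$
Here $R^{\rm lin}$ collects the relevant monomials of character $0$, which are $1$, the low $y_j$ and the high $I_j$. The part $R^{\rm rel}$ collects the other relevant monomials.

A relevant monomial has:

* at most three high factors;
* at most five factors $z_j,\bar z_j$ at modes that are not frozen;
* degree at most $12\Lambda^2\le J$.

Its low part has $|m|_1\le1$. By (5), the number of possible low exponents $k$ is at most
$$J^{12}\prod_{j\text{ low}}\frac{1+\mu_j}{1-\mu_j}\le CJ^{12}(3\Lambda)^{2\sqrt\Lambda+1}\le J^{13}.$$
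So the number of low parts of relevant monomials is $\preceq1$.

Let $\mathcal K$ be the set of nonzero characters of relevant monomials that conserve mass and momentum. Put $\Omega_k=\sum_jk_jj^2$.

**Lemma 3.** Let $k\in\mathcal K$.

(a) If $|k|_1\le5$, then $\Omega_k\ne0$.

(b) If $k_j\ne0$ for some $|j|>J^5$, then $|\Omega_k|\ge J^4$.

(c) $\langle\Omega_k\rangle^{-1}\preceq\langle i\rangle^{-1}$ for $i\in\operatorname{supp}k$, and $\langle\Omega_k\rangle^{-1}\preceq\Gamma_{ij}$ for distinct high $i,j\in\operatorname{supp}k$.

*Proof.* (a) The conservation laws force $z^k=z_az_b\bar z_c\bar z_d$ with $a+b=c+d$ and $c\notin\{a,b\}$. Then $\Omega_k=-2(a-c)(b-c)\ne0$.

(b), (c) If $\operatorname{supp}k\subset[-J^5,J^5]$ there is nothing to prove. Otherwise, list the modes of the high factors of $z^k$ as $|j_1|\ge|j_2|\ge|j_3|$, with $j_3=0$ if there are only two. The low factors contribute at most $J^2$ to the momentum and $J^3$ to $\Omega_k$. So there are at least two high factors, and $|j_1|-|j_2|\le|j_3|+J^2$. Both claims therefore follow from
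$$|\Omega_k|\ge\tfrac12|j_1|\max(1,|j_3|-J^2).\tag{10}$$

To prove (10), distinguish three cases.

* All high factors have the same sign. Then $|\Omega_k|\ge j_1^2-J^3$.
* There are two, of opposite signs. Then $0<|j_1-j_2|\le J^2$, so $|\Omega_k|\ge2|j_1|-J^2-J^3$.
* Up to conjugation they are $z_az_b\bar z_c$, with $c\notin\{a,b\}$. Put $t=a+b-c$, so that $|t|\le J^2$ and $a^2+b^2-c^2=t^2-2(a-t)(b-t)$. The integers $a-t$ and $b-t$ are nonzero. The larger modulus is at least $(|j_1|-J^2)/2$, and the smaller is at least $|j_3|-J^2$.

Since $|j_1|>J^5$, (10) holds in each case. ∎

### The inductive statement

The cell of level $0$ is *reached*. A cell of level $n+1$ is reached if its parent is reached and *survives*, in the sense defined below. On each reached cell we construct a real Hamiltonian $H_n=\omega_n\cdot I+R_n$, modulo constants. It depends only on the cell and satisfies
$$|\omega_{n,j}-\beta^{-2}j^2|\le\sum_{l<n}s_l^{0.99},\qquad\mathcal N(R_n-R_n^{\rm rel})\le Js^2,\qquad\mathcal N(R_n)\le\begin{cases}Js^{4/3},&n=0,\\ Js^2,&n\ge1.\end{cases}\tag{11}$$

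**Level 0.** The symmetric coefficients of $\int|z|^{2l}\frac{dx}{2\pi}$ are at most $1$. As in (9), its norm is at most $(Cs^{1/3})^{2l}$. It is annihilated by every $E_A$: the coefficients of $I_i$ and $I_{i'}$ both equal $l^2\int|\tilde z|^{2l-2}\frac{dx}{2\pi}$, where $\tilde z$ omits the modes of $A$. Thus $\mathcal N(R_0)\le Cs^{4/3}$, and the terms with $l\ge3$ contribute at most $C\beta^2s^2$.

The integrable quartic part is
$$\tfrac12\,I\cdot\mathsf TI,\qquad\mathsf T_{ij}=f'(0)(2-\delta_{ij}).$$
Its norm is at most $C(r^2+J\sigma)^2\le s^2$, because $c_0=0$. The other quartic monomials contain no action, by momentum conservation. They are relevant unless all four factors are high, and the all-high terms have norm at most $Cr^4\le s^2$. This proves (11) for $n=0$.

### The step

Let $\mathcal K^*$ be the set of $k\in\mathcal K$ with $|k|_1\ge6$ and support in $[-J^5,J^5]$. Then $\#\mathcal K^*\preceq1$, and the support of every $k\in\mathcal K^*$ contains a frozen mode. A reached cell *survives* if
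$$|k\cdot\omega_n|\ge s^{0.9}\qquad\text{for all }k\in\mathcal K^*.\tag{12}$$
For $k\in\mathcal K\setminus\mathcal K^*$, Lemma 3 gives $|k\cdot\omega_n|\ge\beta^{-2}|\Omega_k|-|k|_1\ge\frac12\beta^{-2}|\Omega_k|>0$.

Put
$$(\delta,e_n)=\begin{cases}(s^{0.9},\ s^{0.1})&\text{if some mode is frozen},\\(\beta^{-2},\ \beta s^{2/3})&\text{otherwise.}\end{cases}$$
Write $R=R_n$ and $\gamma=\mathcal N(R)/\delta$. On a surviving cell, using $s_0=\beta$ when $n=0$, we have
$$\frac1{|k\cdot\omega_n|}\preceq\frac1{\delta\langle\Omega_k\rangle}\quad(k\in\mathcal K),\qquad\gamma\preceq e_ns,\qquad\gamma\,\mathcal N(R)\preceq e_ns^3,\qquad e_n\le s^{0.1}.\tag{13}$$

Define $\chi=\chi_n$ by multiplying each term of $R^{\rm rel}$ of character $k$ by $\mathrm i/(k\cdot\omega_n)$. Then $\chi$ is real, has degree at most $J$, and satisfies
$$\{\omega_n\cdot I,\chi\}=-R^{\rm rel},\qquad\|\chi\|\preceq\gamma.$$

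**Lemma 4.** If $F$ is a Hamiltonian of degree at most $d$, then $\mathcal N'(\{F,\chi\})\preceq d\,\gamma s^{-1}\mathcal N'(F)$.

*Proof.* Relevant monomials have $\preceq1$ low parts and at most three high factors. So the norm of a series of relevant monomials is $\preceq$ the supremum of the norms of its terms.

Consider first a term of $\chi$ containing no high action. All its high modes lie in the support of its character $k$, and its norm is $\preceq\gamma/\langle\Omega_k\rangle$.

The other terms have the form $\chi_{\mathfrak n,i}\,\mathfrak nI_i$ with $i$ high. The monomial $\mathfrak n$ has at most one high factor, whose mode $l$ satisfies $|l|\le J^2$. Neither the relevance of $\mathfrak nI_i$ nor its divisor depends on $i$. The bound on $E_AR$ therefore shows that $\chi_{\mathfrak n}=\lim_{|i|\to\infty}\chi_{\mathfrak n,i}$ exists, and that
$$|\chi_{\mathfrak n,i}-\chi_{\mathfrak n}|\,\|\mathfrak n\|\,r^2\preceq\gamma/\langle i\rangle .$$
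For $i=l$ this inequality is trivial.

Put $\psi=\sum\chi_{\mathfrak n}\mathfrak n$ and $M=\sum_{i\text{ high}}I_i$, and write $\chi=\varphi+M\psi$. By the preceding bounds and Lemma 3(c), each of $\varphi$ and $r^2\psi$ has these properties:

* its norm is $\preceq\gamma$;
* its part involving a given high mode $i$ has norm $\preceq\gamma/\langle i\rangle$;
* its part involving two given high modes $i\ne j$ has norm $\preceq\gamma\,\Gamma_{ij}$.

Fix disjoint pairs $A,B$. Split $\varphi=\sum\varphi_{ab}$ and $\psi=\sum\psi_{ab}$ over $a,b\in\{0,1\}$. Here $a=1$ marks the monomials involving a mode of $A$, and $b=1$ those involving a mode of $B$. Put $\chi_{ab}=\varphi_{ab}+M\psi_{ab}$. Since $\|M\|\le r^2$,
$$\|\chi_{00}\|\preceq\gamma,\qquad\|\chi_{10}\|\preceq\gamma\theta_A,\qquad\|\chi_{01}\|\preceq\gamma\theta_B,\qquad\|\chi_{11}\|\preceq\gamma\theta_{AB}.$$
These bounds persist if some terms of $M$ are omitted. We indicate such omissions by a tilde.

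If $G$ does not involve the modes of $A=(i,i')$, then
$$E_A\{F,G\}=\{E_AF,G\},\qquad E_A\{F,(I_i+I_{i'})G\}=0.$$
For the second identity, note that $(I_i+I_{i'})\{F,G\}$ has equal coefficients of $I_i$ and $I_{i'}$, while both coefficients vanish in $G\{F,I_i+I_{i'}\}$. Consequently
$$E_AE_B\{F,\chi\}=\{E_AE_BF,\tilde\chi_{00}\}+E_A\{E_BF,\tilde\chi_{10}\}+E_B\{E_AF,\tilde\chi_{01}\}+E_AE_B\{F,\chi_{11}\}.$$
By (8) and $\theta_A\theta_B\le\theta_{AB}$, the primed norm of this expression is $\preceq d\gamma s^{-1}\theta_{AB}\,\mathcal N'(F)$. The same argument without $B$ bounds $E_A\{F,\chi\}$. Finally, (8) bounds $\{F,\chi\}$ itself. ∎

Write the bound of Lemma 4 as $d\zeta\mathcal N'(F)$, with $\zeta\preceq\gamma/s$. Put $\operatorname{ad}F=\{F,\chi\}$, which raises degrees by at most $J$. The part $F_d$ of degree $d$ of a Hamiltonian $F$ satisfies $\mathcal N'(F_d)\le e^{-d/\Lambda}\mathcal N(F)$, by (5). Also
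$$\sum_{l\ge1}\frac{\zeta^l}{l!}\prod_{i=0}^{l-1}(d+iJ)=(1-J\zeta)^{-d/J}-1\le2\zeta d\,e^{2\zeta d}.$$
Since $2\zeta\le1/(2\Lambda)$, summation over $d$ gives
$$\sum_{l\ge1}\frac{\mathcal N'(\operatorname{ad}^lF)}{l!}\preceq\gamma s^{-1}\mathcal N(F).\tag{14}$$
Therefore, by (13),
$$\Delta_n=\sum_{l\ge1}\Big(\frac{\operatorname{ad}^lR}{l!}-\frac{\operatorname{ad}^lR^{\rm rel}}{(l+1)!}\Big)\qquad\text{satisfies}\qquad\mathcal N'(\Delta_n)\preceq e_ns^2.\tag{15}$$

We define
$$H_{n+1}=e^{\operatorname{ad}}H_n=(\omega_n\cdot I+R^{\rm lin})+(R^{\rm irr}+\Delta_n).$$
The first bracket is $\omega_{n+1}\cdot I$ up to a constant, and the second is $R_{n+1}$. Then $|\omega_{n+1}-\omega_n|_\infty\preceq s$. In every subcell,
$$\mathcal N_{n+1}(R_{n+1})\le J^{-12}\cdot Js^2+s^{2.09}\le(J+1)s_{n+1}^2\le J_{n+1}s_{n+1}^2 .$$
This proves (11) at level $n+1$.

## 5. Most actions survive

Put $Z_n=H_n^{\rm int}$, so that $Z_{n+1}=Z_n+\Delta_n^{\rm int}$ modulo constants. Let $\pi_n$ be the projection on the low modes of level $n$. On a reached cell define
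$$\nu_n(\xi)=\nabla Z_n(\pi_n\xi).$$

**Lemma 5.** On each reached cell, $[D^2Z_n(\pi_n\xi)-\mathsf T]\le\beta^{0.008}$. For admissible $\xi$, as long as its cells are reached,
$$|\nu_n-\omega_n|_\infty\preceq s,\qquad|\nu_{n+1}-\nu_n|_\infty\preceq e_ns.\tag{16}$$

*Proof.* We have $D^2Z_0(0)=\mathsf T$. By Lemma 2 and (11),
$$[D^2Z_n(\pi_n\xi)-D^2Z_n(c_n)]\preceq s^{0.01}$$
throughout the cell, in particular at $\pi_n\xi=c_{n+1}$. By Lemma 2 and (15), $[D^2\Delta_n^{\rm int}(c_{n+1})]\preceq s^{0.1}$. Summing over the levels gives the first claim.

For (16), apply the gradient bound of Lemma 2 to $R_n^{\rm int}$ and $\Delta_n^{\rm int}$. It remains to replace $\pi_n\xi$ by $\pi_{n+1}\xi$ in $\nabla Z_{n+1}$. This costs $O(s^{10})$ by (3), since the entries of the Hessian are bounded. ∎

**Lemma 6.** Let $v,k$ be nonzero finitely supported integer vectors with
$$|v\cdot\mathsf Tk|\ge\tfrac1{36}|f'(0)|\,|v|_*|k|_*.\tag{17}$$
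Suppose that $\alpha_j^2\ge s_m$ on $\operatorname{supp}v$. Then for all $\eta>0$,
$$\mathbb P\big(\xi\text{ lies in a reached cell of level }m\text{ and }|k\cdot\nu_m(\xi)|<\eta\big)\le C\eta\,|v|_1/h_m .$$

*Proof.* By (3), $v$ is supported on low modes of level $m$. Put $g=k\cdot\nu_m$. By Lemma 5, on each reached cell $\partial_vg$ has constant sign and $|\partial_vg|\ge|f'(0)|/72$. Let $\bar g=\max(-\eta,\min(\eta,g))$. For each reached cell $\mathcal C$,
$$\mathbb P(\mathcal C\cap\{|g|<\eta\})\le C\,|\mathbb E\,\mathbf 1_{\mathcal C}\,\partial_v\bar g|\le C\sum_j|v_j|\,|\mathbb E\,\mathbf 1_{\mathcal C}\,\partial_j\bar g|.$$
Let $\mathsf p_j$ be the density of $\xi_j$, and let $U$ be a grid interval of length $h_m$. Integration by parts gives
$$\Big|\int_U\mathsf p_j\,\partial_j\bar g\,d\xi_j\Big|\le\eta\big(2\sup_U\mathsf p_j+\operatorname{Var}_U\mathsf p_j\big)\le\eta\Big(\frac2{h_m}\int_U\mathsf p_j+3\operatorname{Var}_U\mathsf p_j\Big).$$
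Integrate in the other variables and sum over the cells. Since $\operatorname{Var}\mathsf p_j=C\alpha_j^{-2}\le C/h_m$, the lemma follows. ∎

**Survival.** Let $k\in\mathcal K^*$ at level $n$, and let $v\ne0$ be its restriction to the frozen modes. Since $\sum k_j=0$ and $|k-v|_1\le5$, we have
$$v\cdot\mathsf Tk=-f'(0)|v|_2^2,\qquad|v|_*,\,|k|_*\le6|v|_2 .$$
So (17) holds.

Let $m\le n$ be the first level with $s_m\le s_n^{0.86}$. By (4), $m\ge1$ and $\alpha_j^2\ge s_m$ on $\operatorname{supp}v$. Minimality of $m$ gives $1/h_m\preceq s_n^{-0.8686}$.

Suppose that $\xi$ is admissible, that its cell of level $n$ is reached, and that (12) fails for $k$. By (16),
$$|k\cdot\nu_m(\xi)|\le s_n^{0.9}+J_n\big(s_n^{0.99}+2s_m^{1.09}\big)<2s_n^{0.9}.$$
By Lemma 6 this event has probability $\preceq s_n^{0.0314}$. Since $\#\mathcal K^*\preceq1$, we lose probability at most $s_n^{0.03}$ at level $n$.

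Thus, with probability $1-O(\beta^{0.03})$, $\xi$ is admissible and all its cells survive. For such $\xi$ the limit $\omega=\lim\omega_n=\lim\nu_n(\xi)$ exists.

**Rational independence.** Fix an integer vector $k\ne0$ with finite support in $\operatorname{supp}a$, and put $\Sigma=\sum k_j$. We find $v$ satisfying (17).

* If $|2\Sigma^2-|k|_2^2|\ge\frac14|k|_2^2$, take $v=k$. Then $k\cdot\mathsf Tk=f'(0)(2\Sigma^2-|k|_2^2)$ and $|k|_*^2\le13\,|2\Sigma^2-|k|_2^2|$.
* Otherwise $0.6|k|_2\le|\Sigma|\le|k|_2$. Take for $v$ the basis vector at some $j\in\operatorname{supp}k$. Then $|v\cdot\mathsf Tk|=|f'(0)||2\Sigma-k_j|\ge0.2|f'(0)||k|_2$ and $|v|_*|k|_*\le4|k|_2$.

If $k\cdot\omega=0$, then $|k\cdot\nu_m|<C_ks_m^{1.09}$ for every $m$. For large $m$, Lemma 6 bounds the probability of this by $C_k's_m^{0.08}$, which tends to $0$. There are countably many $k$, so rational independence fails only on a null set.

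Call $\xi$ *good* if it is admissible, all its cells survive, and $(\omega_j)_{a_j\neq0}$ is rationally independent. The good set is Borel and has probability $1-O(\beta^{0.03})$.

## 6. Proof of Theorem 1 and the Corollary

For $(z,y)\in\ell^1_\varpi\times\mathbb R^{\rm low}$ define
$$\mathbf n(z,y)=\max\Big(\max_{j\text{ low}}\frac{\varpi_j|z_j|}{\rho_j},\ \max_{j\text{ low}}\frac{|y_j|}\sigma,\ \frac{2\|z^{\rm high}\|_\varpi}r\Big),$$
and define $\mathbf n'$ likewise. Put $\hat z=(z,(|z_j|^2-c_j)_{j\text{ low}})$. On the unit ball of $\mathbf n$ we have $|G|\le\|G\|$.

**Lemma 7.** Let $G$ be a real Hamiltonian of degree at most $d$. Along its flow, $\hat z$ obeys a polynomial vector field. On the unit ball of $\mathbf n$, this field has norm at most $d\|G\|/\sigma$ and Lipschitz constant at most $d^2\|G\|/\sigma$. The same holds with primes.

*Proof.* It suffices to estimate the contribution of one term $G=z^ky^mP$. The low $z_j$, the $y_j$ and the high $z_j$ components are, respectively,
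$$-\mathrm i(\partial_{\bar z_j}+z_j\partial_{y_j})G,\qquad\mathrm ik_jG,\qquad-\mathrm i\partial_{\bar z_j}G.$$
The weight $\varpi$ is submultiplicative. By momentum conservation, in each $z_j$ component $\varpi_j$ is at most the product of the weights of the factors present. The three contributions to $\mathbf n$ are therefore at most $\|G\|$ times
$$|k_j|\rho_j^{-2}+m_j\sigma^{-1},\qquad|k_j|\sigma^{-1},\qquad2qr^{-2}.$$
Each is at most $d/\sigma$, by (6). These bounds are multilinear in at most $d$ factors, which gives the Lipschitz estimate. ∎

**The transformations.** Fix a good $\xi$. Put
$$t_n=\tfrac12+2^{-n-2},\qquad D_n=\{z:\mathbf n_n(\hat z)<t_n\},\qquad\operatorname{dist}_n(z,z')=\mathbf n_n(\hat z-\hat z').$$
The set $D_n$ is open, $H_n$ is smooth on it, and $\|z-z'\|_\varpi\le\operatorname{dist}_n(z,z')$. On $T_\xi$ we have $\mathbf n_n(\hat z)\le\frac12$. By (7),
$$D_{n+1}\subset\{\mathbf n'(\hat z)<t_{n+1}\},\qquad\operatorname{dist}_n(z,z')\le\mathbf n'(\hat z-\hat z')\le\operatorname{dist}_{n+1}(z,z').$$

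For $G=\chi_n$, both primed bounds of Lemma 7 are $\preceq e_n$. Hence they are at most $s_n^{0.09}<2^{-n-4}$. So the flow of $\chi_n$ starting in $D_{n+1}$ stays in $\{\mathbf n'(\hat z)<t_n\}\subset D_n$ up to time $1$.

Its time-one map $\phi_n:D_{n+1}\to D_n$ is a symplectic diffeomorphism onto an open set. It has Lipschitz constant at most $\exp(s_n^{0.09})$ from $\operatorname{dist}_{n+1}$ to $\operatorname{dist}_n$. Taylor's formula and (14) give $H_n\circ\phi_n=H_{n+1}$, modulo constants.

Put $\Phi_{n,l}=\phi_n\circ\dots\circ\phi_{l-1}$. This map is $2$-Lipschitz from $(D_l,\operatorname{dist}_l)$ to $(D_n,\operatorname{dist}_n)$. Hence
$$\operatorname{dist}_n(\Phi_{n,l+1}z,\Phi_{n,l}z)\le2s_l^{0.09}\qquad(z\in T_\xi).\tag{18}$$
So $\Phi_{n,l}$ converges uniformly on $T_\xi$ to a continuous map $\Psi_n:T_\xi\to D_n$, with $\operatorname{dist}_n(\Psi_nz,z)\le4s_n^{0.09}$.

Define $\Phi=\Psi_0=\Phi_{0,n}\circ\Psi_n$. If $\Phi z=\Phi z'$, then $\Psi_nz=\Psi_nz'$ for all $n$, because $\Phi_{0,n}$ is injective. Letting $n\to\infty$ gives $z=z'$. Thus $\Phi$ is injective.

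**Invariance.** For $z\in T_\xi$, the curve $z(t)=(e^{-\mathrm i\omega_jt}z_j)_j$ is $C^1$ in $\ell^1_\varpi$, and
$$\dot z-V_{H_n}(z)=-\mathrm i(\omega-\omega_n)z-V_{R_n}(z).$$
Apply Lemma 7 to each homogeneous part of $R_n$ on the ball of radius $\frac12$, where degree $d$ gains a factor $2^{1-d}$. Together with $|\omega-\omega_n|_\infty\le2s_n^{0.99}$, this shows that for $n\ge1$ the vector above has length at most $s_n^{0.9}$ for the infinitesimal metric of $\operatorname{dist}_n$.

The map $\Phi_{0,n}$ is symplectic with invertible differential, and $H_0\circ\Phi_{0,n}=H_n$ modulo constants. So $V_{H_0}\circ\Phi_{0,n}=D\Phi_{0,n}V_{H_n}$ on $T_\xi$. Therefore $v_n(t)=\Phi_{0,n}(z(t))$ satisfies
$$\|\dot v_n-V_{H_0}(v_n)\|_\varpi\le2s_n^{0.9}.$$
Passing to the limit in Duhamel's formula shows that $\Phi(z(t))$ is a solution.

**Estimates.** We have $\sup\|\phi_n-\mathrm{id}\|_\varpi\preceq e_n(\beta^{0.79}+s_n^{1/3})$. If no mode is frozen, this gives the bound $\beta s_n^{1/2}$. Otherwise $s_n\le\beta^{2.35}$ by (4), and it gives the bound $\beta^{0.78}s_n^{0.099}$. Summing over $n$,
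$$\|\Phi(z)-z\|_\varpi\le3\beta^{1.012}.$$
The same two cases in (16) give $|\omega-\nu_0|_\infty\le C\beta^{2.5}$. Lemma 2, applied to the terms of order at least six in $R_0$, and (3) give
$$\nu_{0,j}=\beta^{-2}j^2+(\mathsf T\xi)_j+O(\beta^{2.5}).$$
Undoing the scaling multiplies distances by $\beta$, and actions and frequencies by $\beta^2$. This proves Theorem 1, with exponents strictly better than stated. ∎

**Proof of the Corollary.** Use the same $X_j$ for the profiles $a^{(l)}=a\mathbf 1_S+l^{-1}a\mathbf 1_{S^c}$ and $a^{(\infty)}=a\mathbf 1_S$. By Fatou's lemma, with probability at least $1-2\varepsilon^\kappa$ the actions are good for $a^{(\infty)}$ and for infinitely many $a^{(l)}$.

Fix $n$. For large such $l$, the radii, frozen modes and corners of levels at most $n$ are those of $a^{(\infty)}$. So the map $\Phi_{0,n}$ is the same for both profiles. The straight tori converge for $\operatorname{dist}_n$ as $l\to\infty$. By (18), each invariant torus is within $4s_n^{0.09}$ of the image of its straight torus under $\Phi_{0,n}$. Let $l\to\infty$ and then $n\to\infty$. ∎

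## 7. Proof of Theorems 2 and 3

Let $a$ be regular. Adding a constant to $w$ and rescaling $\varepsilon$, we may assume (2). This is harmless, since all exponents obtained are strictly better than stated.

Put $x(j)=\log(1/\alpha_j)$, which is nondecreasing in $|j|$. For small $\beta$, the quantity $x(t)^2/t$ is nonincreasing on the positive integers. For large $t$ this follows from $tw'\le w/2$, and for bounded $t$ from $\log(1/\beta)\to\infty$. So $x^2$ is subadditive. Since $1/t\le w'(t)\le Ct^{-1/2}$ for large $t$, we also have
$$\langle i\rangle\alpha_i\le C\langle j\rangle\alpha_j\quad(|i|\ge|j|),\qquad|x(j+1)-x(j)|\le C\langle j\rangle^{-1/2}.\tag{19}$$

Fix a surviving cell of level $n$, and write $\chi=\sum_{k\in\mathcal K}\chi_k(I)z^k$. Each $\chi_k$ is affine in the actions. List the modes of the factors of $z^k$ as $|j_1|\ge|j_2|\ge\dots\ge|j_q|$, and set $\rho_j=r$ for high $j$. By (13), on $D_n$,
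$$|\chi_k(I)|\preceq s^{1.1}\langle\Omega_k\rangle^{-1}\prod_l\rho_{j_l}^{-1}.\tag{20}$$

**Lemma 8.** For $k\in\mathcal K$,
$$\alpha_{j_1}^{-2}\prod_l\frac{\alpha_{j_l}}{\rho_{j_l}}\le s^{-1.02}\prod_{l\ge3}\alpha_{j_l}^{1/500}.$$

*Proof.* Put $\mathcal L=\log(1/s)$, $x_l=x(j_l)$ and $U_l=\log(\rho_{j_l}/\alpha_{j_l})$. We must show that
$$2x_1-\sum_lU_l\le1.02\,\mathcal L-\tfrac1{500}\sum_{l\ge3}x_l.$$
By (3) and the definition of the radii, $U_l\ge\max(x_l/5,\ x_l-0.51\mathcal L)$. Momentum conservation and subadditivity give $x_1^2\le\sum_{l\ge2}x_l^2$.

*Case $x_1\ge6\mathcal L$.* We have $x_1-x_2\le\sum_{l\ge3}x_l^2/(x_1+x_2)$. If $x_l\le0.18x_1$, the $l$-th summand is at most $0.18x_l$. Otherwise $x_l\ge1.08\mathcal L$, so $U_l\ge0.52x_l$, while the summand is at most $x_l/2$. In both cases it is at most $U_l-0.02x_l$. Adding the inequality $x_1+x_2-U_1-U_2\le1.02\mathcal L$ gives the claim.

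*Case $x_1<6\mathcal L$.* By (2), $\log\langle j_l\rangle=O(\sqrt{\mathcal L})$. So every $j_l$ is low and $\rho_{j_l}\ge s^{0.34}$. With $x_*=0.425\mathcal L$, this yields
$$U_l\ge\tfrac15\min(x_l,x_*)+(x_l-x_*)_+ .$$
By the triangle inequality in $\ell^2$ and the inequality $\sqrt{ab}\le\frac54a+\frac15b$,
$$x_1\le\sum_{l\ge2}(x_l-x_*)_++\Big(x_*\sum_{l\ge2}\min(x_l,x_*)\Big)^{1/2}\le\sum_{l\ge2}U_l+\tfrac54x_*.$$
Also $x_1\le U_1+\frac45x_*$. Hence $2x_1\le\sum U_l+0.88\mathcal L$. Since $0.02x_1\le0.12\mathcal L$, we get $2x_1\le0.99\sum U_l+\mathcal L$. Finally, $0.01U_l\ge x_l/500$. ∎

Put $Y_j=(\langle j\rangle/\beta)^{1/2000}$. Let $\mathbb G$ be the law of $(\alpha_jg_j)_j$, a Borel probability measure on the separable Banach space $\ell^1_\varpi$. If continuous maps $\Theta_K$ converge to $\Theta$ uniformly on a compact set $E$, then
$$\mathbb G(\Theta E)\ge\limsup_K\mathbb G(\Theta_KE).\tag{21}$$
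Indeed, $\Theta_KE$ eventually lies in any given neighbourhood of the compact set $\Theta E$.

**Lemma 9.** Let $E\subset D_{n+1}\cap\{z:|z_j|\le\frac32Y_j\alpha_j\text{ for all }j\}$ be compact. Then
$$\big||\phi_n(z)_j|-|z_j|\big|\le s^{0.06}\alpha_j\langle j\rangle^{-0.9}\quad(z\in E),\qquad\mathbb G(\phi_nE)\ge e^{-s^{0.06}}\,\mathbb G(E).$$

*Proof.* For $K>J$, let $\Pi_K$ be the projection on $|j|\le K$. The Hamiltonian $\chi\circ\Pi_K$ obeys the same bounds as $\chi$. Its vector field converges to $V_\chi$ uniformly on compact sets, with uniform Lipschitz bounds. By Gronwall's lemma its time-one map converges to $\phi_n$ uniformly on $E$. By (21), it suffices to prove the lemma for $\chi\circ\Pi_K$, whose flow moves only finitely many coordinates.

By (2), $2Y_j\alpha_j^{1/500}\le\eta_j:=\beta^{1/1000}\langle j\rangle^{-4}$. So (20) and Lemma 8 give, on $D_n$,
$$|\chi_k(I)|\prod_l(2Y_{j_l}\alpha_{j_l})\le W_k:=s^{0.07}\,\alpha_{j_1}^2\,\frac{\langle j_1\rangle^{0.001}}{\langle\Omega_k\rangle}\prod_{l\ge3}\eta_{j_l}.$$
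To sum over $k$ we use three facts.

* We have $\langle\Omega_k\rangle^{-1}\preceq\langle j_1\rangle^{-1}$, by Lemma 3.
* Given the signs and $j_3,\dots,j_q$, each of $j_1,j_2$ determines the other.
* The sum $\sum_j\langle j\rangle\eta_j$ is small. So sums over $q$, the signs and $j_3,\dots,j_q$ converge geometrically, even with the extra weight $\mathcal P=\prod_{l\ge3}\langle j_l\rangle$.

*The moduli.* The terms $-\mathrm iz_j\sum_k(\partial_{I_j}\chi_k)z^k$ of the vector field only rotate $z_j$, because the sum is real. Hence, as long as $|z_i|\le2Y_i\alpha_i$ for all $i$,
$$\Big|\frac d{dt}|z_j|\Big|\le\alpha_j^{-1}\sum_k|k_j|W_k\preceq s^{0.07}\alpha_j\langle j\rangle^{-0.9}.$$
For the terms with $j\in\{j_1,j_2\}$ we used $\alpha_{j_1}\le\alpha_j$. For the others we used the factor $\eta_j$ and the bound $\sum_{|i|\ge|j|}\alpha_i^2\le C\langle j\rangle\alpha_j^2$ from (19). By continuity, the condition $|z_i|\le2Y_i\alpha_i$ persists up to time $1$. This proves the first claim.

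*The measure.* We claim that
$$\frac{\alpha_{j_1}^2}{\langle\Omega_k\rangle}\Big|\sum_jk_j\alpha_j^{-2}\Big|\preceq\mathcal P\,\langle j_1\rangle^{-3/2}.\tag{22}$$
We always have $\alpha_{j_1}^2|\sum k_j\alpha_j^{-2}|\le J$. This proves (22) when $\mathcal P\ge\frac12|j_1|^{1/2}$. Otherwise $\sum_{l\ge3}|j_l|\le\mathcal P<\frac12|j_1|^{1/2}$, and there are two cases.

* If the first two factors of $z^k$ have the same sign, then $|\Omega_k|\ge j_1^2/2$.
* If they have opposite signs, then $|j_1-j_2|\le\mathcal P$. By (19), $1-\alpha_{j_1}^2/\alpha_{j_2}^2\le C\mathcal P\langle j_1\rangle^{-1/2}$, and $\alpha_{j_1}^2/\alpha_{j_l}^2\le C\mathcal P/\langle j_1\rangle$ for $l\ge3$.

In both cases (22) follows.

Let $Q=\sum_{|j|\le K}I_j/\alpha_j^2$. Along the flow,
$$|\dot Q|\le\sum_k\Big|\sum_jk_j\alpha_j^{-2}\Big|W_k\preceq s^{0.07}\sum_{j_1}\langle j_1\rangle^{-1.499},$$
so $|\dot Q|\le s^{0.06}$. In the moving coordinates, $\mathbb G$ has density proportional to $e^{-Q}$, and the flow preserves Lebesgue measure. This proves the second claim. ∎

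**Proof of Theorem 2.** For either law of $X_0$, the condition
$$\beta^{1/50}\langle j\rangle^{-3/4}\le\sqrt{X_j}\le Y_j\qquad\text{for all }j\tag{23}$$
fails with probability $O(\beta^{1/25})$. Let $\xi$ be good and satisfy (23), and let $z\in T_\xi$. Apply Lemma 9 successively to $\phi_{l-1},\dots,\phi_n$. Its hypothesis is maintained at each stage, and we get
$$\big||\Phi_{n,l}(z)_j|-\sqrt{\xi_j}\big|\le2\beta^{0.06}\alpha_j\langle j\rangle^{-0.9}\le2\beta^{0.04}\sqrt{\xi_j}.\tag{24}$$
Take $n=0$ and let $l\to\infty$. ∎

**Proof of Theorem 3.** Under $\mathbb G$, the actions are $\xi_j=\alpha_j^2X_j$ with $X_j$ standard exponential. Let $\mathcal G$ be the set of $z$ whose actions are good, satisfy (23), and satisfy
$$\operatorname{dist}\big(\xi_j,\{h_n,2h_n,3h_n,\dots\}\big)\ge s_n^{1.05}\qquad\text{for all }n,j.\tag{25}$$
For high $j$, (25) follows from admissibility. For each low $j$ it fails with probability at most $4s_n^{1.05}/h_n$, because the density of $\xi_j$ is decreasing. Hence $\mathbb G(\mathcal G)\ge1-C\beta^{0.03}$. Choose a compact set $E\subset\mathcal G$ with $\mathbb G(E)\ge1-2C\beta^{0.03}$.

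For $z\in E$ put $\Theta_l(z)=\Phi_{0,l}(z)$ and $\Theta(z)=\Phi(z)$, using the maps attached to the actions of $z$. By (25), the cells of level $l$ cut $E$ into finitely many disjoint compact pieces. So $\Theta_l$ is continuous. By (18), $\Theta_l\to\Theta$ uniformly on $E$.

We show that $\Theta_l$ is injective. Since $|\{I_j,\chi_n\}|\le J\|\chi_n\|\preceq s_n^{1.1}$, the map $\Phi_{n,l}$ changes each action by at most $2s_n^{1.09}$. By (25), the actions of $\Phi_{n,l}(z)$ lie in the same level-$n$ cell as those of $z$. So the point $\Phi_{n,l}(z)$ determines the map $\phi_n$, and hence the point $\Phi_{n+1,l}(z)$. By induction on $n$, the point $\Theta_l(z)$ determines $z$.

The images of the pieces are therefore disjoint. By (24), Lemma 9 applies $l$ times to each piece, and
$$\mathbb G(\Theta_lE)\ge e^{-2\beta^{0.06}}\,\mathbb G(E).$$
By (21), $\mathbb G(\Theta E)\ge1-C'\beta^{0.03}\ge1-\varepsilon^\kappa$. Every point of $\Theta E$ lies on a torus of Theorem 2. On that torus, (24) gives $\big||u_j(t)|/|u_j(0)|-1\big|\le5\beta^{0.04}\le\varepsilon^\kappa$ for all $t$ and $j$. ∎
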